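\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,esint}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Volume growth and macroscopic scalar curvature]{Volume growth of manifolds with macroscopic scalar curvature lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a dimensional constant, the largest volume of a ball in an $n$-manifold with non-negative Ricci curvature whose macroscopic scalar curvature at a given scale is bounded below. Gromov's codimension two inequality holds unchanged at every scale when $n\leq5$. When $n\geq6$ it acquires a second term, of order $r^{n-1-2/(n-3)}$, which is optimal and disappears as the scale tends to zero.
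\end{abstract}

\maketitle

\section{Introduction}

The purpose of this note is to find the sharp form of Gromov's volume growth inequality when scalar curvature is measured at a positive scale. Write $V(x,r)=\vol(B_r(x))$ and let $\omega_n$ be the volume of the unit ball of $\R^n$. Following Guth \cite{Guth}, let $\widetilde V(x,\rho)$ be the volume of the $\rho$-ball about a lift of $x$ in the universal cover of $B_\rho(x)$. The \emph{macroscopic scalar curvature at scale $\rho$} is\footnote{Guth converts $\widetilde V(x,\rho)$ into the scalar curvature of a space form. This is only a reparametrization.}
\[ S_\rho(x):=\frac1{\rho^{2}}\Big(1-\frac{\widetilde V(x,\rho)}{\omega_n\rho^n}\Big). \]
As $\rho\to0$, $S_\rho$ converges locally uniformly to $R_g/(6(n+2))$. Set
\[ \kappa:=n-2\quad\text{if }3\leq n\leq5,\qquad\qquad\kappa:=n-1-\frac2{n-3}\quad\text{if }n\geq6. \]

\begin{theorem}\label{thm:main}
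Let $(M^n,g)$, $n\geq3$, be complete with $\Ric_g\geq0$. If $S_\rho\geq\sigma>0$ on $B_r(p)$ for some $0<\rho\leq r$, then
\begin{equation}\label{eq:main}
V(p,r)\leq C(n)\big(\sigma^{-1}r^{n-2}+\rho^{n-\kappa}r^{\kappa}\big).
\end{equation}
In particular, if $n\leq5$ then $V(p,r)\leq C(n)\sigma^{-1}r^{n-2}$, whatever the scale $\rho$.
\end{theorem}

The estimate is optimal in all three parameters.

\begin{theorem}\label{thm:sharp}
Let $n\geq3$, $\sigma\rho^2\leq\frac12$ and $r\geq\sigma^{-1/2}$. There is a complete $(M^n,g)$ with $\Ric_g\geq0$ and $S_\rho\geq\sigma$ everywhere, and a point $p\in M$, such that
\[ V(p,r)\geq c(n)\big(\sigma^{-1}r^{n-2}+\rho^{n-\kappa}r^{\kappa}\big). \]
\end{theorem}

(One always has $\sigma\rho^2<1$, which explains the last sentence of Theorem \ref{thm:main}. For $r\leq\sigma^{-1/2}$ the Bishop inequality is at least as good as \eqref{eq:main}. For $n\geq6$, the second term dominates exactly when $r^{n-5}\geq\sigma^{3-n}\rho^{1-n}$.)

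Gromov \cite{Gromov} conjectured that $\Ric_g\geq0$ and $R_g\geq\sigma$ imply $V(p,r)\leq C(n)\sigma^{-1}r^{n-2}$. Linear growth in dimension three is due to Munteanu--Wang \cite{MW}, with a second proof by Chodosh--Li--Stryker \cite{CLS}. The full conjecture was recently proven by Ge \cite{Ge}, Kong--Zhu \cite{KZ} and Antonelli \cite{Ant}; see Hu--Huang--Liu \cite{HHL} for the case where $R_g\geq\sigma$ on a definite fraction of the ball. The conjecture is the limit $\rho\to0$ of Theorem \ref{thm:main}, in every dimension. Decaying lower bounds as in \cite{CLS} are also covered.\footnote{Suppose $M$ is noncompact and $S_\rho\geq d(x_0,\cdot)^{-\alpha}$ outside a compact set, where $0\leq\alpha<2$. Apply \eqref{eq:main} to $B_r(p)$ with $d(x_0,p)=2r$ and use $V(x_0,r)\leq3^nV(p,r)$. This gives $V(x_0,r)\leq C(n)(r^{n-2+\alpha}+\rho^{n-\kappa}r^\kappa)$ for large $r$.}

For a fixed $\rho>0$, the hypothesis gives no positive lower bound for $R_g$, even on average; it is satisfied by Ricci-flat products $K3\times\R^{n-4}$. The best previous estimate in this setting is the bound $V(p,r)\leq Cr^{n-1}$ of Kong--Zhu \cite{KZ}, which needs only a volume deficit for the balls of $M$ itself. The question of whether macroscopic scalar curvature detects the second missing dimension was raised for Urysohn width by Alpert--Balitskiy--Guth \cite{ABG}. Without a Ricci bound, Kumar--Sen \cite{KS} showed that it does not when $n\geq4$. Theorems \ref{thm:main} and \ref{thm:sharp} answer the corresponding question for volume: the number of missing dimensions is two for $n\leq5$ and $1+\frac2{n-3}$ for $n\geq6$.

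The proof starts from an argument of Antonelli \cite{Ant}, which reduces the problem to balls that almost split off $\R^{n-1}$. A pointwise bound on $R_g$ forces such a ball to be small. Under our hypothesis it can be arbitrarily large, and two new estimates are needed. The first (Lemma \ref{lem:unwind}) says that a collapsed circle of length $\ell$ can be unwound near a unit ball unless the splitting map has Hessian energy of order $\ell^{n-2}$ there (for $n\geq4$). In a ball of radius $s$, the energy available per unit ball is $\ell s^{-2}$. Comparing the two gives the threshold $\ell\sim s^{-2/(n-3)}$. The second (Lemma \ref{lem:deficit}) bounds the volume deficit of the unwound ball \emph{linearly} by the energy of the $n-1$ splitting functions. This is what makes the constant in \eqref{eq:main} independent of the scale.

The manifolds that attain the second term come from the circle surgery of Sha--Yang \cite{SY} and Anderson \cite{And}. X.~Zhu \cite{Zhu} recently used the same manifolds to compare volume with Urysohn widths, so only their extremality is new here. They are closed and depend on $r$. We do not determine the best asymptotic growth exponent of a single noncompact manifold when $n\geq6$.

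\section{Proof of main result}

Unless indicated otherwise, $C$ and $c$ are positive constants depending only on $n$. For a map $u=(u^1,\dots,u^k)$ we write $G=(\langle\nabla u^a,\nabla u^b\rangle)$ for its Gram matrix. Splitting maps and admissible sequences are defined in Appendix \ref{app}, where we also list the facts about them that we use. We use the Bishop--Gromov and Poincar\'e inequalities freely, and we drop the index $i$ of a sequence when no confusion can arise.

Our starting point is the following selection lemma. The argument is due to Antonelli \cite[Propositions 4.4 and 4.5]{Ant}; see also \cite[Section 2]{HHL}. Since we need property (b), a proof is included in Appendix \ref{app}.

\begin{lemma}[Selection]\label{lem:select}
For $0\leq k\leq n-1$ and $\eta>0$ there are $\eps,c,\Lambda>0$, depending on $n$ and $\eta$, with the following property. Let $M^n$ be complete with $\Ric\geq0$, and let $u:B_s(p)\to\R^k$ be harmonic with $|\nabla u^a|\leq2$. Let $f\geq|G-I|+s^2|\nabla^2u|^2$ be a function with $\fint_{B_s(p)}f\leq\eps$, and let $0\leq t_0\leq cs$. Then there are $x\in B_{s/8}(p)$ and a positive $t\in[t_0,s/8]$ such that
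\begin{enumerate}[label=\textup{(\alph*)}]
\item $t^{-k}V(x,t)\geq c\,s^{-k}V(p,s)$;
\item $\fint_{B_\tau(x)}f\leq\Lambda\fint_{B_s(p)}f$ for all $\tau\leq s/2$;
\item either $t=t_0$, or $B_{2t}(x)$ contains a $(k+1,\eta)$-splitting ball with radius in $[ct,t]$.
\end{enumerate}
\end{lemma}

Set $m:=\max\{n-3,1\}$. The next lemma is the source of the exponent $\kappa$.

\begin{lemma}[Unwinding]\label{lem:unwind}
Let $(M_i^n,p_i)$ be complete with $\Ric\geq0$, and put $v_i=V(p_i,1)$. Let $u_i$ be harmonic maps to $\R^{n-1}$, defined on balls about $p_i$ whose radii tend to infinity, with $u_i(p_i)=0$ and $|\nabla u_i^a|\leq2$. Suppose that for every fixed $R$,
\begin{equation}\label{eq:unwind}
\fint_{B_R(p_i)}|G_i-I|\to0,\qquad v_i^{-m}\fint_{B_R(p_i)}|\nabla^2u_i|^2\to0.
\end{equation}
Then, along a subsequence, there are domains $U_i\supset B_{R_i}(p_i)$ with $R_i\to\infty$ and normal coverings $(\hat U_i,\hat p_i)\to(U_i,p_i)$ such that $(\hat U_i,\hat p_i)$ converges to $\R^n$ and the lifts $\hat u_i$ converge to $(x^1,\dots,x^{n-1})$.
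\end{lemma}

\begin{proof}
Put $k=n-1$. By Proposition \ref{prop:facts}(i) and (iii), we may assume that $(M_i,p_i)\to\R^k\times Y$ and that $u_i$ converges to the projection, where $Y$ is a point, a circle or a line. If $Y$ is a line, we take the trivial covering of $M_i$. So assume that $Y$ is compact.

\medskip
\noindent\emph{Claim 1}. For each $R$, the map $u_i$ is a submersion on $B_R(p_i)$ when $i$ is large.

\begin{proof}
Suppose that $y=y_i\in B_R(p_i)$ are critical points along a subsequence, and translate $u$ so that $u(y)=0$. Constants in this proof may depend on $R$.

It suffices to find scales $t_i$ such that, after rescaling about $y$ by $t_i^{-1}$, the manifolds subconverge to $\R^k\times S^1$ and the maps to the projection. Indeed, we can then rescale further, by factors tending to infinity slowly enough, so that the limit is $\R^n$ and the maps converge to $k$ of the coordinates. By Proposition \ref{prop:facts}(ii) and (iv), $u$ is then part of a coordinate system at $y$, a contradiction. The use of this nondegeneracy to construct fibrations is familiar; see \cite{HH}.

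If $Y$ is a circle, take $t_i=1$. If $Y$ is a point, then $v=v_i\to0$. We will choose a large constant $K$, and then a larger constant $A$. Since $V(y,1)$ is comparable to $v$, we can let $t_i$ be the smallest number in $[Av,1]$ such that
\begin{equation}\label{eq:stop}
K^{-1}v\leq t^{-k}V(y,t)\leq Kv\qquad\text{for all }t\in[t_i,1].
\end{equation}
By \eqref{eq:unwind}, $\int_{B_1(y)}|\nabla^2u|^2=o(v^{1+m})$. Hence, uniformly for $t\in[t_i,1]$,
\begin{equation}\label{eq:E}
E(t):=t^2\fint_{B_t(y)}|\nabla^2u|^2\leq o(1)\,v^mt^{3-n}\leq o(1)\,(v/t)^m.
\end{equation}
We have $|\nabla G|\leq C|\nabla^2u|$, and the square roots of the bounds in \eqref{eq:E} form a geometric series over dyadic scales. So the Poincar\'e inequality and a telescoping sum give $\fint_{B_t(y)}|G-I|=o(1)$, uniformly for $t\in[t_i,1]$.

It follows that Proposition \ref{prop:facts}(i) applies after rescaling by $\tau_i^{-1}$, for any $\tau_i\in[t_i,1]$. Each resulting limit is a product $\R^k\times Y'$. By \eqref{eq:stop} and Proposition \ref{prop:facts}(iii), its unit ball has $\mathcal H^n$-measure at most $K/A$. If $A/K$ is large, this forces $Y'$ to be a point or a circle of diameter less than $1/2$. Consequently, for large $i$,
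\begin{equation}\label{eq:sep}
|u(x)|\geq\tfrac12d(x,y)\qquad\text{whenever }t_i\leq d(x,y)\leq1,
\end{equation}
since a sequence of counterexamples would give a limit with $\diam Y'\geq\sqrt3/2$.

We now show that the volume ratio in \eqref{eq:stop} does not drift. Fix a smooth $\chi:\R^k\to[0,1]$ that equals $1$ on $\{|\xi|\leq1/8\}$ and is supported in $\{|\xi|<1/4\}$. Define
\[ \mu(t):=t^{-k}\int_{B_1(y)}\chi(u/t),\qquad t\in[t_i,1]. \]
By \eqref{eq:sep}, the integrand has compact support in $B_t(y)$. It equals $1$ on $B_{ct}(y)$. So $\mu(t)$ is comparable to $t^{-k}V(y,t)$, with constants depending only on $n$. With $F(\xi)=\chi(\xi)\xi$ we have
\[ t\mu'(t)=-t^{-k}\int_{B_1(y)}(\Div F)(u/t). \]
Let $\bar G=\fint_{B_t(y)}G=I+o(1)$. Since $u$ is harmonic,
\[ 0=t\sum_{a,b}(\bar G^{-1})_{ba}\int_{B_1(y)}\big\langle\nabla\big(F_a(u/t)\big),\nabla u^b\big\rangle=\sum_{a,c}\int_{B_1(y)}\partial_cF_a(u/t)\,(G\bar G^{-1})_{ca}. \]
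Therefore
\[ |t\mu'(t)|\leq Ct^{-k}\int_{B_t(y)}|G-\bar G|\leq C\sqrt{E(t)}\,\mu(t). \]
By \eqref{eq:E}, $\int_{t_i}^1\sqrt{E(t)}\,dt/t\to0$, so $\mu(t_i)/\mu(1)\to1$.

Thus $t_i^{-k}V(y,t_i)$ is comparable to $v$, with constants independent of $K$ and $A$. If $K$ is large, both inequalities in \eqref{eq:stop} are strict at $t=t_i$, and so $t_i=Av$. Then $t_i^{-n}V(y,t_i)\geq(KA)^{-1}$. Hence the factor $Y'$ at scale $t_i$ is not a point, and it must be a circle.
\end{proof}

\noindent\emph{Claim 2}. For each $R$ and large $i$ there is a domain $U\supset B_{R-1}(p_i)$ on which $u_i$ is a trivial circle bundle over $D_R=\{|\xi|<R\}\subset\R^k$.

\begin{proof}
Let $R'=R+\diam Y+2$. Since $u_i$ converges to the projection, $u_i^{-1}(D_R)\cap B_{R'}(p_i)$ contains $B_{R-1}(p_i)$ and is contained in $B_{R'-1}(p_i)$. Let $U$ be the component of this set that contains $p_i$. Then $u_i:U\to D_R$ is proper, and it is a submersion by Claim 1. By Ehresmann's theorem it is a trivial bundle, whose fiber is a closed connected $1$-manifold.
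\end{proof}

Apply Claim 2 with $R\to\infty$ slowly, and let $\hat U_i\cong D_R\times\R$ be the universal cover of $U_i$. The sequence $(\hat U_i,\hat p_i)$ is admissible. By Proposition \ref{prop:cover}(ii), the lifts $\hat u_i$ satisfy the hypothesis of Proposition \ref{prop:facts}(i). So a subsequence converges to $\R^k\times\hat Y$, with $\hat u_i$ converging to the projection. The set $\{\hat u_i=0\}$ is a properly embedded line through $\hat p_i$. Hence, for each $T$ and large $i$, it contains a point at distance $T$ from $\hat p_i$. Thus $\hat Y$ is unbounded, and it is a line by Proposition \ref{prop:facts}(iii).
\end{proof}

For a harmonic map $u$ to $\R^{n-1}$, put $\nu:=*(du^1\wedge\dots\wedge du^{n-1})$. This is a $1$-form, defined up to sign. If the gradients of $u$ are bounded, then $|\nu|\leq C$ and $|\nabla\nu|\leq C|\nabla^2u|$. Define the energy density
\[ \mathcal E(u):=|\nabla^2u|^2+\sum_{a=1}^{n-1}\Ric(\nabla u^a,\nabla u^a)+\Ric(\nu,\nu). \]
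Let $\beta$ be a $1$-form, possibly defined only up to sign, and let $\phi\geq0$ be a cutoff function. In the integrated Bochner formula for $\phi\beta$, the terms containing $|\nabla\phi|^2$ cancel. This leaves
\begin{equation}\label{eq:bochner}
\int\phi^2\big(|\nabla\beta|^2+\Ric(\beta,\beta)\big)\leq\int\phi^2\big(|d\beta|^2+|d^*\beta|^2\big)+C\int\phi|\nabla\phi||\beta||\nabla\beta|.
\end{equation}
Taking $\beta=du^a$ and $\beta=\nu$, we find that an $(n-1,\eps)$-splitting map on $B_s(p)$, with $\eps\leq1$, satisfies
\begin{equation}\label{eq:energy}
s^2\fint_{B_{s/2}(p)}\mathcal E(u)\leq C\sqrt\eps.
\end{equation}
This use of $\nu$ comes from \cite{Ant,KZ}. The following lemma converts \eqref{eq:energy} into a bound on macroscopic scalar curvature.

\begin{lemma}[Volume deficit]\label{lem:deficit}
Let $(N_i,p_i)$ be an admissible sequence converging to $\R^n$. Let $u_i:B_{100}(p_i)\to\R^{n-1}$ be harmonic maps converging uniformly to $(x^1,\dots,x^{n-1})$, and suppose that $\int_{B_{100}(p_i)}\mathcal E(u_i)\leq e_i\to0$. Then for large $i$ there is a point $y_i\in B_2(p_i)$ with
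\[ V(y_i,1)\geq\big(1-C(n)e_i\big)\,\omega_n. \]
\end{lemma}

\begin{proof}
Write $B_R=B_R(p_i)$ and $e=e_i$, and let $D_R$ be the ball of radius $R$ about $0$ in $\R^n$. For a harmonic coordinate system $z$ with Gram matrix $G$, put $J=\sqrt{\det G}$. In these coordinates the metric is $G^{-1}$, and Lebesgue measure is $da=J\,dV$. Our coordinates will always satisfy $|G|\leq C$, so that $|G^{-1}|\leq CJ^{-2}$.

\medskip
\noindent\emph{Claim 1}. There is a harmonic function $w$ such that $z=(u,w)$ converges uniformly to the identity on $B_{50}$ and
\begin{equation}\label{eq:zenergy}
\int_{B_{40}}\Big(|\nabla^2z|^2+\sum_{a=1}^n\Ric(\nabla z^a,\nabla z^a)\Big)\leq Ce.
\end{equation}

\begin{proof}
By Proposition \ref{prop:facts}(ii), there are harmonic functions $w_0$ converging to $x^n$ on $B_{100}$. By Proposition \ref{prop:facts}(iv), $(u,w_0)$ is a coordinate system on $B_{90}$. Choose the orientation so that $\nu-dw_0\to0$ in $L^2(B_{90})$. We have no rate for the Hessian of $w_0$, so we use these coordinates only to integrate $\nu$.

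By Proposition \ref{prop:negative}, for each fixed $l$ the integrals $\int_{B_{80}}J^{-l}\,dV$ are bounded in terms of $n$ and $l$ when $i$ is large. Let $|\cdot|_0$ denote the Euclidean norm in the coordinates, and put $q=2n/(n+1)<2$. Since $|d\nu|_0\leq CJ^{-2}|d\nu|$, H\"older's inequality gives
\[ \Big(\int_{D_{70}}|d\nu|_0^q\,da\Big)^{2/q}\leq C\int_{B_{80}}|d\nu|^2\,dV\leq Ce. \]
The Euclidean Poincar\'e lemma in $L^q$ \cite{IL} provides a decomposition $\nu=df+\beta$ on $D_{70}$ with $\|\beta\|_{W^{1,q}}\leq C\|d\nu\|_{L^q}$. Since $W^{1,q}$ embeds in $L^{2n/(n-1)}$, a second application of H\"older's inequality gives
\[ \int_{B_{60}}|\beta|^2\,dV\leq C\int_{D_{70}}|\beta|_0^2J^{-1}\,da\leq Ce. \]

Let $w$ be harmonic on $B_{60}$ with $w-f\in W^{1,2}_0(B_{60})$. Then
\[ \int|d(w-f)|^2=-\int\langle\nu-\beta,d(w-f)\rangle\leq\|d^*\nu\|_2\|w-f\|_2+\|\beta\|_2\|d(w-f)\|_2. \]
By the Dirichlet Poincar\'e inequality, $\|d(w-f)\|_2^2\leq Ce$, and therefore $\int_{B_{60}}|dw-\nu|^2\leq Ce$. In particular, $d(w-w_0)\to0$ in $L^2$. As $w-w_0$ is harmonic, we may add a constant to $w$ so that $w\to x^n$ uniformly on $B_{50}$.

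Finally, apply \eqref{eq:bochner} to $dw-\nu$, whose exterior derivative and divergence are $O(|\nabla\nu|)$. After absorbing the last term, we get
\[ \int_{B_{40}}\Big(|\nabla(dw-\nu)|^2+\Ric(dw-\nu,dw-\nu)\Big)\leq Ce. \]
Since $\Ric\geq0$, this and the bound on $\mathcal E(u)$ imply \eqref{eq:zenergy}.
\end{proof}

From now on $G$ and $J$ refer to the coordinates $z$. After composing $z$ with a linear map that tends to the identity, we may assume $\fint_{B_{40}}G=I$. The Poincar\'e inequality gives $\int_{B_{40}}|G-I|^2\leq Ce$, and in particular $\vol(B_{40}\cap\{J<1/2\})\leq Ce$. Proposition \ref{prop:negative} then yields
\begin{equation}\label{eq:Q}
\int_{D_{10}}Q\,da\leq Ce,\qquad\text{where }Q:=|G-I|^2+J^{-4}\mathbf 1_{\{J<1/2\}}.
\end{equation}
Put $h=G^{-1}-I$ and $j=J^{-1}$. For every Euclidean unit vector $\theta$,
\begin{equation}\label{eq:taylor}
\begin{gathered}
j=1+\tfrac12\tr h+O(Q),\qquad|\theta|_g=1+\tfrac12h(\theta,\theta)+O(Q),\qquad G=I-h+O(Q),\\
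|h|^2+(j-1)^2+(|\theta|_g-1)^2\leq CQ.
\end{gathered}
\end{equation}
On $\{J\geq1/2\}$ this is Taylor's theorem. On $\{J<1/2\}$ every term is $O(J^{-4})$. Below, $\Delta_0$ and $\partial^2$ denote the Euclidean Laplacian and Hessian.

\medskip
\noindent\emph{Claim 2}. For each fixed $\Psi\in C_c^\infty(D_3)$, both $\int\Delta_0\Psi\,\tr h\,da$ and $\int\partial^2\Psi\cdot h\,da$ are $O(e)$.

\begin{proof}
The coordinates are harmonic, so $\Delta_g\Psi=G\cdot\partial^2\Psi$. By Bochner's formula and \eqref{eq:zenergy},
\[ \int(G\cdot\partial^2\Psi)(\tr G-n)\,j\,da=\int\Psi\,\Delta_g\tr G\,dV=O(e). \]
By \eqref{eq:Q} and \eqref{eq:taylor}, the left side equals $-\int\Delta_0\Psi\,\tr h\,da+O(e)$. This proves the first estimate. The second follows from it and from
\[ 0=\int\Delta_g\Psi\,dV=\int(G\cdot\partial^2\Psi)\,j\,da=\int\Big(\tfrac12\Delta_0\Psi\,\tr h-\partial^2\Psi\cdot h\Big)da+O(e).\qedhere \]
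\end{proof}

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\medskip
\noindent\emph{Claim 3}. There is a point $y\in D_1$ with $\int\chi(d(y,\cdot))\,dV\geq\int_{\R^n}\chi(|\xi|)\,d\xi-Ce$.

\begin{proof}
Let $a\in D_1$ and $b=a+t\theta$, with $0\leq t\leq2$. The distance $d(a,b)$ is at most the length $L=\int_0^t|\theta|_g(a+s\theta)\,ds$ of the coordinate segment. By \eqref{eq:taylor} and the Cauchy--Schwarz inequality,
\begin{align*}
\chi(L)j(b)&=\chi(t)+\chi(t)(j(b)-1)+\chi'(t)(L-t)+O\big((L-t)^2+(j(b)-1)^2\big)\\
&=\chi(t)+\frac{\chi(t)}2\tr h(b)+\frac{\chi'(t)}2\int_0^th_{a+s\theta}(\theta,\theta)\,ds+O\Big(Q(b)+\int_0^tQ(a+s\theta)\,ds\Big).
\end{align*}
Since $\chi(d(a,b))\geq\chi(L)$, integration over $b$ in polar coordinates gives
\begin{multline}\label{eq:ball}
\int\chi(d(a,\cdot))\,dV\geq\int\chi(|\xi|)\,d\xi+\frac12\int P(\xi)\cdot h(a+\xi)\,d\xi\\
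-C\int_{D_2}|\xi|^{1-n}Q(a+\xi)\,d\xi,
\end{multline}
where
\[ P(s\theta)=\chi(s)I-\lambda(s)\,\theta\otimes\theta,\qquad\lambda(s)=-s^{1-n}\int_s^\infty\chi'(t)t^{n-1}\,dt. \]

Let $\psi$ be the radial function that vanishes for $s\geq2$ and satisfies $(n-1)\psi'=s(\chi-\lambda)$. Using $\lambda'=\chi'-(n-1)\lambda/s$, we find $\psi''+(n-2)\psi'/s=\chi$. These two equations are the radial and tangential components of
\[ P=(\Delta_0\psi)I-\partial^2\psi. \]
Near the origin $\psi'=O(s^{2-n})$ and $\psi''=O(s^{1-n})$, so $\psi\in W^{2,1}(\R^n)$ and the identity holds in the sense of distributions.

Integrate \eqref{eq:ball} against $\varphi(a)\,da$, where $\varphi\in C_c^\infty(D_1)$ is a fixed probability density. The last term contributes $O(e)$ by \eqref{eq:Q}. With $\Psi=\varphi*\psi\in C_c^\infty(D_3)$, the term containing $h$ contributes
\[ \frac12\int\big(\Delta_0\Psi\,\tr h-\partial^2\Psi\cdot h\big)\,da, \]
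which is $O(e)$ by Claim 2. So the required inequality holds on average, and hence at some point.
\end{proof}

Claim 3 says that $\int_1^2|\chi'(t)|\,(\omega_nt^n-V(y,t))\,dt\leq Ce$. For $t\in[1,2]$, the Bishop--Gromov inequality gives $\omega_nt^n-V(y,t)\geq\omega_n-V(y,1)$. The lemma follows.
\end{proof}

Together, the three lemmas bound the volume of a ball that almost splits off $\R^{n-1}$.

\begin{lemma}\label{lem:main}
There are $\eps,C>0$, depending only on $n$, with the following property. Let $M^n$ be complete with $\Ric\geq0$, and let $B_s(p)$ be an $(n-1,\eps)$-splitting ball with $s\geq1$. If $S_1\geq\sigma>0$ on $B_s(p)$, then
\[ V(p,s)\leq C\big(\sigma^{-1}s^{n-2}+s^{n-1-2/m}\big). \]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples, with splitting maps $u_i$, for which $\eps_i\to0$ and $C_i\to\infty$. Put $\ell=s^{1-n}V(p,s)$. Since $V(p,s)\leq\omega_ns^n$ and $\sigma<1$, we have
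\begin{equation}\label{eq:contra}
\sigma s^2\to\infty,\qquad s\to\infty,\qquad\ell^ms^2\to\infty.
\end{equation}

We first note that there is an $\eta=\eta(n)>0$ such that every $(n,\eta)$-splitting ball $B_t(y)$ has $V(y,t)\geq ct^n$. Indeed, if $\eta\to0$, then Proposition \ref{prop:facts}(i) and (iii) apply at the scale $t'=\eta^{1/(2n)}t$ and give $V(y,t')/(t')^n\to\omega_n$.

Apply Lemma \ref{lem:select} on $B_{s/2}(p)$ with this $\eta$, with $k=n-1$ and $t_0=1$, and with $f=|G-I|+s^2\mathcal E(u)$. The average of $f$ tends to zero by \eqref{eq:energy}. Let $x$ and $t$ be the resulting point and radius, and put $v=V(x,1)$. If $t=1$, then $v\geq c\ell$ by (a). If $t>1$, then $V(x,2t)\geq ct^n$ by (c), so $v\geq c$. In either case, \eqref{eq:contra} gives $v^ms^2\to\infty$. By (b), for each fixed $R$,
\begin{equation}\label{eq:good}
\fint_{B_R(x)}|G-I|\to0,\qquad s^2\fint_{B_R(x)}\mathcal E(u)\to0.
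\end{equation}

Thus Lemma \ref{lem:unwind} applies to $u-u(x)$ at the base points $x$. It gives coverings $(\hat U,\hat x)$ converging to $\R^n$. By \eqref{eq:good} and Proposition \ref{prop:cover}(ii), $\int_{B_{100}(\hat x)}\mathcal E(\hat u)\leq s^{-2}$ for large $i$. Lemma \ref{lem:deficit} now gives a point $\hat y\in B_2(\hat x)$ with $V(\hat y,1)\geq(1-Cs^{-2})\omega_n$. Its projection $y$ lies in $B_s(p)$, and $\widetilde V(y,1)\geq V(\hat y,1)$ by Proposition \ref{prop:cover}(i). Hence $\sigma\leq S_1(y)\leq Cs^{-2}$, contradicting \eqref{eq:contra}.
\end{proof}

It remains to pass from splitting balls to arbitrary balls.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both the hypothesis and \eqref{eq:main} are compatible with scaling, so we assume $\rho=1$. Then $\sigma<1$ and $r\geq1$.

Let $\eps_{n-1}$ be the constant $\eps$ of Lemma \ref{lem:main}. For $k=n-2,\dots,0$, let $\eps_k$ be the constant $\eps$ of Lemma \ref{lem:select} for $\eta=\eps_{k+1}$. Apply that lemma with $t_0=0$ to a $(k,\eps_k)$-splitting ball $B_s(y)$. We obtain a $(k+1,\eps_{k+1})$-splitting ball $B_{s'}(y')\subset B_s(y)$ with $s'\leq s$ and $(s')^{-k}V(y',s')\geq cs^{-k}V(y,s)$. Since $k\leq n-2$ and $s'\leq s$, the same inequality holds with $n-2$ in place of the exponent $k$.

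Every ball is $(0,\eps_0)$-splitting. So after $n-1$ steps we reach an $(n-1,\eps_{n-1})$-splitting ball $B_s(y)\subset B_r(p)$ with $s\leq r$ and
\[ r^{2-n}V(p,r)\leq Cs^{2-n}V(y,s). \]
If $s\leq1$, the right side is at most $C$. If $s\geq1$, Lemma \ref{lem:main} bounds it by $C(\sigma^{-1}+s^{1-2/m})$. Finally, $\max\{0,1-2/m\}=\kappa-(n-2)$, so $s^{1-2/m}\leq r^{\kappa-(n-2)}$. This proves \eqref{eq:main}.
\end{proof}

\section{Sharpness of main result}

We prove Theorem \ref{thm:sharp} by attaining each of the two terms separately.

For the first term, take $S^2(\lambda)\times\R^{n-2}$, where $\lambda$ is the radius of the sphere. Its balls are simply connected, so $\widetilde V(x,\rho)=F(\rho/\lambda)\,\omega_n\rho^n$ for a fixed function $F$. This function decreases to $0$, and $1-F(t)\sim t^2/(3(n+2))$ as $t\to0$. Hence $1-F(t)\geq\min\{a^2t^2,1/2\}$ for some $a=a(n)\in(0,1)$. With $\lambda=a\sigma^{-1/2}$ we obtain $S_\rho\geq\sigma$ and $V(p,r)\geq c\sigma^{-1}r^{n-2}$.

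This settles the theorem if $n\leq5$, or if $r/\rho$ is bounded by a dimensional constant. For the second term, we perform a surgery on the circle factor of $S^{n-1}(R)\times S^1$ near every point, as in \cite[Section 1.5.2]{Zhu}. We write the metric explicitly.

Let $n\geq6$ and $N=n-2$, and let $R$ be large. Consider metrics of the form
\begin{equation}\label{eq:ansatz}
g=\frac{dt^2}{U(t)Z(t)}+t^2g_{S^N}+U(t)\,d\vartheta^2,\qquad t\leq1.
\end{equation}
The choice $U=1$, $Z=1-t^2/R^2$ gives the product of a circle with a ball of $S^{n-1}(R)$. The Ricci tensor of \eqref{eq:ansatz} is diagonal, and its values on unit vectors are
\begin{align*}
&\Ric_\vartheta=-\frac{\sqrt Z}{2t^N}\big(t^N\sqrt Z\,U'\big)',\\
&\Ric_t=\Ric_\vartheta-\frac{NUZ'}{2t},\\
&t^2\Ric_{S^N}=(N-1)(1-Z)+Z\big((N-1)(1-U)-tU'\big)-\tfrac12tUZ'.
\end{align*}

Fix a smooth nondecreasing function $\psi\geq t^2$ with $\psi=1/8$ on $[0,1/4]$ and $\psi=t^2$ on $[1/2,1]$. Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,1/4]$ and $\zeta=0$ on $[1/2,1]$. For a small $\mu>0$, set
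\[ Z=1-\frac{\psi}{R^2},\qquad U(t)=1-\mu\int_t^1\frac{\zeta(s)}{s^N\sqrt{Z(s)}}\,ds. \]
Then $t^N\sqrt Z\,U'=\mu\zeta$ and $Z$ are nonincreasing, so $\Ric_t\geq\Ric_\vartheta\geq0$ wherever $U\geq0$. Moreover $(N-1)(1-U)-tU'=O(\mu)$. This is clear on $[1/4,1]$, and on $(0,1/4]$ the two multiples of $t^{1-N}$ cancel. Hence
\[ t^2\Ric_{S^N}\geq\frac{N-1}{8R^2}-C\mu, \]
which is positive for $\mu=c(n)R^{-2}$.

The function $U$ has a unique zero $t_*$, which is comparable to $\mu^{1/(N-1)}$. We give $\vartheta$ the period
\[ \ell=\frac{4\pi}{\sqrt{Z(t_*)}\,U'(t_*)}=\frac{4\pi t_*^N}{\mu}\asymp R^{-2/(n-3)}. \]
Then \eqref{eq:ansatz}, on $t_*\leq t\leq1$, is a smooth metric on $D^2\times S^N$. It has $\Ric\geq0$ and diameter at most $C$, and it agrees with the product metric for $t\geq1/2$.

Choose a maximal disjoint family of balls $\{t\leq1\}$ in $S^{n-1}(R)$. Over each of them, replace the product $S^{n-1}(R)\times(\R/\ell\mathbb Z)$ by this copy of $D^2\times S^N$. The result is a closed manifold $M$ with
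\[ \Ric\geq0,\qquad\diam M\leq CR,\qquad\vol(M)\geq cR^{n-1}\ell,\qquad V(x,1)\leq C\ell\ \text{ for all }x. \]
Forgetting $\vartheta$ defines a $1$-Lipschitz map $\Pi:M\to S^{n-1}(R)$. There is a $\Lambda=\Lambda(n)$ such that $W:=\Pi^{-1}(B_{10}(\Pi(x)))\subset B_\Lambda(x)$ for every $x$.

Every loop in $B_1(x)$ is contractible in $W$. To see this, push it off the spheres $\{t=t_*\}$, which have codimension two. Its projection bounds a disc in $B_1(\Pi(x))$. Since $n-1\geq3$, this disc can be pushed off the centers of the balls $\{t\leq t_*\}$, and then radially out of those balls. So the loop is homotopic in $W$ to a multiple of the circle fiber. By maximality of the family, $W$ contains a whole copy of $D^2\times S^N$, in which the fiber bounds a disc.

It follows that $B_1(x)$ lifts injectively to the universal cover of $B_\Lambda(x)$. The Bishop--Gromov inequality in that cover gives
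\[ \widetilde V(x,\Lambda)\leq\Lambda^nV(x,1)\leq C\ell\leq\tfrac12\omega_n\Lambda^n \]
once $R\geq R_0(n)$. Rescale $M$ by the factor $\rho/\Lambda$. Then $S_\rho\geq\frac12\rho^{-2}\geq\sigma$ everywhere. If $r/\rho$ is large, we may take $R=cr/\rho$, so that $B_r(p)=M$ and
\[ V(p,r)\geq c\rho^nR^{n-1-2/(n-3)}\geq c\rho^{n-\kappa}r^\kappa. \]
This completes the proof of Theorem \ref{thm:sharp}.

The same argument applies to the product of the $(n-1)$-dimensional example with $\R$. Thus for $n\geq7$ the second term in \eqref{eq:main} cannot be dropped even among noncompact manifolds.

\appendix

\section{Splitting maps}\label{app}

\begin{definition}
A harmonic map $u:B_s(p)\to\R^k$ is \emph{$(k,\eps)$-splitting} if $|\nabla u^a|\leq2$ for each $a$ and
\[ \fint_{B_s(p)}\big(|G-I|+s^2|\nabla^2u|^2\big)\leq\eps. \]
A ball is $(k,\eps)$-splitting if it carries such a map. For $k=0$ the condition is vacuous.
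\end{definition}

\begin{definition}
A sequence $(N_i,p_i)$ of pointed connected $n$-manifolds with $\Ric\geq0$ is \emph{admissible} if, for each $R$, the closed ball of radius $R$ about $p_i$ is compact for large $i$.
\end{definition}

An admissible sequence subconverges in the pointed Gromov--Hausdorff sense. We use the following known results about the limit.

\begin{proposition}\label{prop:facts}
Let $(N_i,p_i)$ be an admissible sequence converging to $(X,p)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $u_i$ be harmonic maps with $u_i(p_i)=0$ that are $(k,o(1))$-splitting on $B_R(p_i)$ for each fixed $R$. Then $X=\R^k\times Y$, and a subsequence of the $u_i$ converges locally uniformly to the projection.
\item Suppose $X=\R^k\times Y$. For each $R$, the coordinates of $\R^k$ are uniform limits of harmonic functions on $B_R(p_i)$. Harmonic maps that converge uniformly to the projection on $B_R(p_i)$ are $(k,o(1))$-splitting on $B_{R'}(p_i)$ for each $R'<R$. If $Y$ contains a line, then $Y$ splits off a factor $\R$.
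\item If $X=\R^{n-1}\times Y$, then $Y$ is a point, a circle or a line, and $V(p_i,R)\to\mathcal H^n(B_R(p))$ for each $R$.
\item Suppose $X=\R^n$, and let $z_i:B_R(p_i)\to\R^n$ be harmonic maps converging uniformly to the identity. Let $R'<R$ and $\eta>0$. For large $i$, $z_i$ is a diffeomorphism from $B_{R'}(p_i)$ onto its image. Moreover, for every ball $B\subset B_{R'}(p_i)$ there is an invertible matrix $T$ such that $Tz_i$ is $(n,\eta)$-splitting on $B$.
\end{enumerate}
\end{proposition}

Parts (i) and (ii) are due to Cheeger--Colding \cite{CC96}; for this form of (i) see \cite[Lemma 2.1]{KW}. Part (iii) follows from volume convergence \cite{Colding} and \cite{CC97}. If $Y$ is not a point, then $X$ has Hausdorff dimension $n$, so the sequence is noncollapsed. Noncollapsed limits have no singularities in codimension one, so $Y$ is a $1$-manifold without boundary. Part (iv) is the case $k=n$ of the transformation theorem, together with the canonical Reifenberg theorem, of Cheeger--Jiang--Naber \cite[Theorems 7.2 and 7.10]{CJN}.

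The second part of the next statement is the covering lemma of Kapovitch--Wilking \cite{KW}.

\begin{proposition}\label{prop:cover}
Let $M^n$ be complete with $\Ric\geq0$. Let $(\hat U,\hat x)\to(U,x)$ be a connected normal covering of a domain $U\supset B_{4t}(x)$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V(\hat x,t)\leq\widetilde V(x,t)$;
\item $\fint_{B_t(\hat x)}\hat f\leq3^n\fint_{B_t(x)}f$ for every function $f\geq0$ with lift $\hat f$.
\end{enumerate}
\end{proposition}

\begin{proof}
The component of the preimage of $B_t(x)$ that contains $\hat x$ is covered by the universal cover of $B_t(x)$. Lifting paths shows that this covering maps the $t$-ball onto $B_t(\hat x)$. This gives (i).

For (ii), lift minimizing geodesics from $x$ to obtain a measurable section $\mathcal F\subset B_t(\hat x)$ over $B_t(x)$. Let $l$ be the number of translates of $\mathcal F$ that meet $B_t(\hat x)$. These translates are disjoint, cover $B_t(\hat x)$, and lie in $B_{3t}(\hat x)$. So $\int_{B_t(\hat x)}\hat f\leq l\int_{B_t(x)}f$ and $l\,V(x,t)\leq3^nV(\hat x,t)$.
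\end{proof}

The following estimate is proved by the John--Nirenberg stopping time argument.

\begin{proposition}\label{prop:negative}
Let $(N_i,p_i)$ be an admissible sequence converging to $\R^n$. Let $z_i:B_{R+10}(p_i)\to\R^n$ be harmonic maps converging uniformly to the identity, and put $J=\sqrt{\det G}$. For each $l\geq1$ and all large $i$,
\[ \int_{B_R(p_i)\cap\{J<1/2\}}J^{-l}\leq C(n,l)\vol\big(B_{R+2}(p_i)\cap\{J<1/2\}\big). \]
\end{proposition}

\begin{proof}
Write $J_B$ for the average of $J$ over a ball $B$, and fix a small $\eta>0$. Composing $z_i$ with a matrix multiplies $J$ by a constant. So by Proposition \ref{prop:facts}(iv), for large $i$ we have $J>0$ and
\begin{equation}\label{eq:osc}
\fint_B|J-J_B|\leq\eta J_B
\end{equation}
for all $B=B_t(y)$ with $y\in B_{R+2}(p_i)$ and $t\leq5$. We may also assume $J_{B_t(y)}\geq3/4$ for $1\leq t\leq5$. By \eqref{eq:osc}, shrinking the radius by a factor of at most two at most halves the average. Hence $J_{B_t(y)}>t/4$ for $t\leq1$.

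Let $\lambda\leq1/2$ and $J(y)<\lambda/8$. Let $B=B_t(y)$, where $t\leq1$ is the largest radius with $J_B\leq\lambda/2$. Then $t<2\lambda$ and $J_{5B}>\lambda/2$. By Chebyshev's inequality, $J<\lambda$ on at least half of $B$. By \eqref{eq:osc}, $J<\lambda/8$ on at most a fraction $2\eta$ of $5B$. The Vitali covering lemma therefore gives
\[ \vol\big(B_r(p_i)\cap\{J<\lambda/8\}\big)\leq C\eta\vol\big(B_{r+2\lambda}(p_i)\cap\{J<\lambda\}\big) \]
for $r\leq R+2$. Iterating with $\lambda=8^{-k}/2$, $k=0,1,\dots$, we obtain
\[ \vol\big(B_R(p_i)\cap\{J<8^{-k}/2\}\big)\leq(C\eta)^k\vol\big(B_{R+2}(p_i)\cap\{J<1/2\}\big). \]
Choose $\eta$ so that $8^lC\eta\leq1/2$, and sum over $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:select}]
We first claim that there is a $\theta=\theta(n,\eta)\in(0,1)$ with the following property. Suppose that $u$ is $(k,\theta)$-splitting on $B_\tau(x)$ for all $\tau\in[t,t/\theta]$, and that $|u(x')-u(x)|\leq t/2$ for some $x'$ with $d(x,x')=t$. Then there is a $(k+1,\eta)$-splitting ball with center in $B_t(x)$ and radius in $[\theta t,t]$.

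If not, take counterexamples with $\theta_i\to0$ and $t=1$. By Proposition \ref{prop:facts}(i) they subconverge to $\R^k\times Y$, and the points $x'$ show that $Y$ is not a point. So $Y$ contains a geodesic segment issuing from its base point. At an interior point of this segment close to the base point, a tangent cone of $\R^k\times Y$ splits off $\R^{k+1}$. Proposition \ref{prop:facts}(ii) then gives $(k+1,\eta)$-splitting balls of a fixed radius for large $i$. This is a contradiction.

Put $s_1=\theta s/16$, and let $E$ be the set of points of $B_{s_1}(p)$ that satisfy (b). By the weak type estimate for the maximal function, we can choose $\Lambda$ so that $\vol(E)\geq\frac12V(p,s_1)$. Take $\eps=\theta/\Lambda$ and $c\leq\theta/8$. For $x\in E$, let $t(x)$ be the maximum of $t_0$ and
\[ \max\big\{d(x,x'):\ d(x,x')\leq2s_1,\ |u(x')-u(x)|\leq\tfrac12d(x,x')\big\}. \]
Since $k<n$, the differential $du_x$ has a kernel, so $t(x)>0$. Also $t(x)\leq2s_1$. By (b) and the claim, (c) holds for the pair $x,t(x)$.

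Choose disjoint balls $B_{t_j}(x_j)$, with $x_j\in E$ and $t_j=t(x_j)$, whose fivefold dilates cover $E$. For $j\neq j'$ we have $t_j+t_{j'}\leq d(x_j,x_{j'})\leq2s_1$. The definition of $t_j$ then gives $|u(x_j)-u(x_{j'})|>\frac12(t_j+t_{j'})$. So the Euclidean balls of radii $t_j/2$ about the points $u(x_j)$ are disjoint, and they lie in a ball of radius $Cs$. Hence $\sum_jt_j^k\leq Cs^k$. (If $k=0$, there is only one ball.) Therefore
\[ V(p,s)\leq C\vol(E)\leq C\sum_jV(x_j,t_j)\leq Cs^k\sup_j\,t_j^{-k}V(x_j,t_j), \]
with $C=C(n,\eta)$. So (a) holds for some $j$.
\end{proof}

\end{document}
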